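\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[top=2.5cm, left=2cm, right=2cm, bottom=4.0cm]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}

\title{Cusp forms of arbitrarily small weight on\\ arithmetic subgroups of $\SU(d,1)$}
\author{Claude}
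\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be an arithmetic subgroup of $\SU(d,1)$ of the first kind, with or without cusps.
We prove that for every rational number $\kappa>0$, some subgroup of finite index in $\Gamma$ has non-zero cusp forms of weight $\kappa$, with a unitary multiplier system.
These forms have no common zero, and their number grows linearly with the index in a tower of abelian covers.
We also find the exact lower limit of the weights of vector-valued cusp forms.
The main step is to show that, on a finite cover of the ball quotient, the K\"ahler class is the pull-back of an ample class on an abelian variety.
\end{abstract}

\section{Introduction}

Fix $d\ge 2$. The group $\SU(d,1)$ acts on the unit ball $\cH\subset\C^d$, with a standard automorphy factor $j(\gamma,z)$.
By a \emph{multiplier system of weight $\kappa$} on a lattice $\Gamma$ we shall mean a function $\ell:\Gamma\times\cH\to\C^\times$, holomorphic in the second variable, such that
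\[
	\ell(\gamma\gamma',z)=\ell(\gamma,\gamma'z)\,\ell(\gamma',z),
	\qquad
	|\ell(\gamma,z)|=|j(\gamma,z)|^\kappa .
\]
If $\kappa=\frac mn$ then $\ell^n=\chi\cdot j^m$ for a unitary character $\chi$ of $\Gamma$, so this is Definition 1 of \cite{hill} with a unitary character.
A \emph{modular form} is a holomorphic function $f$ on $\cH$ with $f(\gamma z)=\ell(\gamma,z)f(z)$.
It is a \emph{cusp form} if the $\Gamma$-invariant function $|f(z)|^2(1-|z|^2)^\kappa$ decays exponentially at each cusp; this is no condition when $\Gamma$ is cocompact.
We write $S(\Gamma,\ell)$ for the space of cusp forms.
If one allows $\Gamma$ to be replaced by a subgroup of finite index, then two questions arise.
\begin{enumerate}
\item
For which $\kappa$ is there a multiplier system of weight $\kappa$?
This is a question about residual finiteness of the pre-images of $\Gamma$ in the covering groups of $\SU(d,1)$.
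For Siegel modular groups of genus at least $2$, Deligne \cite{deligne} showed that only half-integral weights are possible.
\item
For which $\kappa$ is there a non-zero form of weight $\kappa$?
The corresponding representation of the universal cover of $\SU(d,1)$ is unitary for every $\kappa>0$, but is in the discrete series only for $\kappa>d$.
General constructions such as Poincar\'e series therefore say nothing about small weights.
\end{enumerate}
In this paper we answer the second question for arithmetic groups of the first kind.

These groups are defined as follows.
Let $k$ be a CM field. Give $V=k^{d+1}$ a Hermitian form which has signature $(d,1)$ at one complex place of $k$ and is definite at the others.
The isometries of $\cO_k^{d+1}$ of determinant $1$ form a lattice in $\SU(d,1)$, and a group commensurable with such a lattice is said to be \emph{arithmetic of the first kind}.
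It has cusps exactly when $[k:\Q]=2$.
The following is known about the first question.

\begin{theorem}[\cite{hill}, \cite{stover-toledo}, \cite{hill-cusps}, \cite{hill-picard}]
\label{thm:known}
Let $\Gamma\subset \SU(d,1)$ be arithmetic of the first kind.
Suppose that $\Gamma$ is cocompact, or that $d=2$, or that some group commensurable with $\Gamma$ has non-zero first inner cohomology.
Then the pre-image of $\Gamma$ in every connected cover of $\SU(d,1)$ is residually finite.
\end{theorem}

This provides multiplier systems of every rational weight, and hence forms of weight $\frac mn$ when $m$ is large in terms of $n$.
Theta series give forms of small integral weight \cite{shimura}, \cite{anderson}, and Freitag and Hill \cite{freitag-hill} have found forms of weight $\frac13$ for $d=2$ and $k=\Q(\sqrt{-3})$.
Our main result is that every positive rational weight occurs, for every $d$ and every $k$.

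\begin{theorem}
\label{thm:main}
Let $\Gamma\subset\SU(d,1)$ be arithmetic of the first kind.
There is a subgroup $\Gamma_1$ of finite index and a surjective homomorphism $p:\Gamma_1\to\Z^e$, with $e>0$, such that the groups $\Gamma_R=p^{-1}(R\,\Z^e)$ have the following property.
For every rational $\kappa>0$ there is a positive integer $R_0$ and a multiplier system $\ell$ of weight $\kappa$ on $\Gamma_{R_0}$, such that
\begin{enumerate}
\item the forms in $S(\Gamma_{R_0},\ell)$ have no common zero in $\cH$;
\item $\dim S(\Gamma_R,\ell)\ge[\Gamma_{R_0}:\Gamma_R]$ for every multiple $R$ of $R_0$.
\end{enumerate}
\end{theorem}

In section 7 we extend the existence statement to vector-valued forms, and show that the range of weights obtained is sharp apart from its endpoint.
As a by-product, Theorem \ref{thm:known} holds for all groups of the first kind.

Theorem \ref{thm:main} is deduced from a geometric statement.
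For a neat group $\Gamma_1$, let $\tilde X$ be the smooth compactification of $\Gamma_1\backslash\cH$, with boundary components $T_v$, and let $\cL$ be the line bundle of weight one forms on $\tilde X$.

\begin{theorem}
\label{thm:ample}
Let $\Gamma\subset\SU(d,1)$ be arithmetic of the first kind.
For some neat subgroup $\Gamma_1$ of finite index there is a morphism $a:\tilde X\to A$ to an abelian variety, an \emph{ample} line bundle $M$ on $A$, and positive integers $n$ and $m_v$, such that
\[
	n\cdot c_1(\cL)=a^*c_1(M)+\sum_v m_v[T_v]
	\qquad\text{in }H^2(\tilde X,\Z).
\]
The map $\Gamma_1\to H_1(A,\Z)$ is surjective.
\end{theorem}

The proofs of Theorem \ref{thm:known} show that the K\"ahler class $\omega$ is a linear combination of cup products of classes of degree one.
Hill obtains this from semi-simplicity of the action of Hecke operators.
Stover and Toledo, by an argument which they attribute to Bergeron, obtain it from Kudla--Millson theory and \cite{bmm}.
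Neither method controls the signs of the coefficients.
To produce sections we need $\omega$ to be a \emph{positive} combination of classes $i\,\theta\wedge\bar\theta$, where the holomorphic $1$-forms $\theta$ and their conjugates span a space defined over $\Q$.

To achieve this, we let $\Gamma$ act on an abelian variety $B$ with a line bundle whose cohomology lies in degree one.
This gives a holomorphic $1$-form $\theta_u$ on $\cH$ for each point $u\in B$, and $\omega$ is a positive multiple of the average of $i\,\theta_u\wedge\bar\theta_u$ over $B$.
At the torsion points, these forms descend to finite covers.
Because the dependence on $u$ is smooth, the average may be replaced in cohomology by a finite sum over torsion points, with positive weights.

The $\theta_u$ are a version of the theta series of Kazhdan \cite{kazhdan} and Shimura \cite{shimura}, and the formula for their average corresponds to the constant term of the theta series of Kudla and Millson \cite{kudla-millson}.
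Equivariant coherent cohomology of abelian varieties was used by Kings and Sprang \cite{kings-sprang} to construct Eisenstein classes.
Dividing an ample class by pulling back along an isogeny is the device used by Pardini \cite{pardini}, and a tower of the same kind appears in the example in section 3 of \cite{hill}.

We do not show that the character $\chi$ attached to $\ell$ has finite order.
We also prove nothing about non-arithmetic lattices, or about arithmetic groups defined by non-commutative division algebras.

\bigskip

Section 2 contains an elementary lemma on averages over a torus, and section 3 collects standard facts.
In section 4 we construct the forms $\theta_u$.
Theorems \ref{thm:ample} and \ref{thm:main} are proved in sections 5 and 6, and section 7 deals with vector-valued forms.

\section{A lemma on averages}

Let $T=\R^m/\Z^m$, with Haar measure of total mass $1$, and let $T[N]$ be its subgroup of $N$-torsion points.

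\begin{lemma}
\label{lem:average}
Let $G$ be a group acting on $T$ by automorphisms, and let $\phi:T\to\R^r$ be a smooth function.
There is a positive integer $N_0$ with the following property.
For each multiple $N$ of $N_0$, there is a $G$-invariant function $c:T[N]\to\R^{>0}$ such that
\[
	\sum_{u\in T[N]}c(u)=1,
	\qquad
	\sum_{u\in T[N]}c(u)\phi(u)=\int_T\phi(u)\,du .
\]
\end{lemma}

\begin{proof}
We may assume that $\int\phi=0$.
Each $G$-orbit $O$ of torsion points is finite, and we put $\phi(O)=\sum_{u\in O}\phi(u)$.
Let $C$ be the set of non-negative linear combinations of the vectors $\phi(O)$, and let $S$ be their linear span.

We claim that $C=S$.
If not, then since $C$ is a convex cone, there is a linear form $\lambda$ which is non-negative on $C$ and positive on some $\phi(O)$.
Whenever $O\subset T[N]$, the set $T[N]$ is the union of $O$ and some other orbits. Hence
\[
	0<\lambda(\phi(O))\le\sum_{u\in T[N]}\lambda(\phi(u))
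	=N^m\sum_{0\ne x\in\Z^m}\widehat{\lambda\circ\phi}\,(Nx).
\]
The Fourier coefficients of a smooth function decay faster than any power, so the right hand side tends to $0$ as $N\to\infty$.
This contradiction proves the claim.

It follows that $S$ is generated as a cone by finitely many of the $\phi(O)$. Choose $N_0$ so that $T[N_0]$ contains these orbits.
If $N_0$ divides $N$, then
$-\sum_{u\in T[N]}\phi(u)=\sum_{O\subset T[N]}b_O\,\phi(O)$
for certain $b_O\ge0$.
We take $c$ to be $1+b_O$ on the orbit $O$, rescaled to have sum $1$.
\end{proof}

\section{Background material}

We are free to replace $\Gamma$ by a subgroup of finite index.
We shall therefore assume that $\Gamma$ is a neat group of isometries of $\cO_k^{d+1}$.
Hermitian forms will be linear in the first variable.

\subsection{The ball and its cusps}

Identify the completion of $V$ at the indefinite place with $\C^{d+1}$, with the form
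\[
	h(x,x)=-|x_0|^2+|x_1|^2+\cdots+|x_d|^2 .
\]
A point $z\in\cH$ corresponds to the line spanned by $n_z=(1,z)$, and $j$ is defined by $\gamma n_z=j(\gamma,z)n_{\gamma z}$. Thus
\begin{equation}
	\label{eq:j}
	1-|\gamma z|^2=|j(\gamma,z)|^{-2}(1-|z|^2).
\end{equation}
The lines $\C n_z$ form the line bundle $\cL$. It has an invariant metric $\|n_z\|^2=1-|z|^2$, whose Chern form is the K\"ahler form
\[
	\omega=-\frac{i}{2\pi}\,\partial\bar\partial\log(1-|z|^2).
\]

A cusp $v$ is an isotropic line in $V$.
Its stabilizer $\Gamma_v$ is a lattice in a Heisenberg group $N_v$ of unipotent matrices.
After a unitary change of the coordinates $x_1,\ldots,x_d$, the corresponding complex line is spanned by $b=(1,1,0,\ldots,0)$. We then use the coordinates
\[
	\zeta=(\zeta_2,\ldots,\zeta_d)=\frac{(z_2,\ldots,z_d)}{1-z_1},
	\qquad
	q=\exp\left(-c\,\frac{1+z_1}{1-z_1}\right).
\]
Here $c>0$ is chosen so that $(\zeta,q)$ are coordinates on the quotient of $\cH$ by the centre of $\Gamma_v$.
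The group $N_v$ acts on $\zeta$ by translations, and preserves the height
\[
	y=\frac{1-|z|^2}{|1-z_1|^2}=\re\frac{1+z_1}{1-z_1}-|\zeta|^2 .
\]
Growth and decay at the cusp are always measured in terms of $y$.

The quotient $X=\Gamma\backslash\cH$ has a smooth projective compactification $\tilde X$ (see \cite{amrt}, \cite{mok}).
Its boundary is a disjoint union of abelian varieties $T_v$, one for each of the finitely many orbits of cusps.
The functions $(\zeta,q)$ are local coordinates near $T_v$, in which $T_v$ has the equation $q=0$.
The conormal bundle of $T_v$ is ample.
We extend $\cL$ to $\tilde X$ using the $N_v$-invariant frame $n_z/(1-z_1)$, whose squared norm is $y$. In particular $\cL$ is trivial near $T_v$.

The next lemma is a form of Koecher's principle.

\begin{lemma}
\label{lem:koecher}
Let $G$ be a holomorphic function on $\cH$, such that $G\circ\gamma-G$ is constant for each $\gamma\in\Gamma_v$.
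Then $G=\sum_{m\ge0}G_m(\zeta)q^m$, so $dG$ extends holomorphically across $T_v$.
If $G$ is $\Gamma_v$-invariant then $G_0$ is constant.
\end{lemma}

\begin{proof}
The map $\gamma\mapsto G\circ\gamma-G$ is a homomorphism to $\C$.
It vanishes on the centre of $\Gamma_v$, in which the commutator subgroup has finite index since $d\ge2$.
Hence $G$ has a Laurent expansion in $q$.
For $m\ne0$ the term $G_m(\zeta)q^m$ is $\Gamma_v$-invariant, so $G_m$ is a section of the $m$-th power of the conormal bundle of $T_v$.
It therefore vanishes for $m<0$.
If $G$ is invariant then $G_0$ is a holomorphic function on $T_v$.
\end{proof}

\subsection{Line bundles on abelian varieties}

The following facts may be found in chapters 2--4 of \cite{birkenhake-lange}.
Every line bundle on an abelian variety $U/\Lambda$ has the form $L(H,\psi)$, where $H$ is a Hermitian form on $U$ with $\im H$ integral on $\Lambda$, and $\psi$ is a semi-character of $\Lambda$.
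Its sections are the functions on $U$ satisfying
\[
	\vartheta(x+\lambda)=\psi(\lambda)\exp\left(\pi H(x,\lambda)+\tfrac\pi2H(\lambda,\lambda)\right)\vartheta(x),
	\qquad\lambda\in\Lambda,
\]
and it has the metric $|\vartheta(x)|^2e^{-\pi H(x,x)}$.
\begin{itemize}
\item
If $\im H$ is even on $\Lambda$, then the semi-characters are the unitary characters.
\item
The bundle is symmetric if and only if $\psi$ takes values in $\{\pm1\}$.
\item
The Euler characteristic of the bundle is non-zero if and only if $H$ is non-degenerate. In that case the cohomology lies in a single degree, which is the number of negative eigenvalues of $H$.
\item
The bundle is ample if and only if $H$ is positive definite. The square of an ample line bundle has no base points.
\end{itemize}

\section{Theta differentials}

\subsection{Line bundles of index one}

By an \emph{index one pair} $(B,L)$ we shall mean a complex abelian variety $B=U/\Lambda$ on which $\Gamma$ acts by automorphisms, and a symmetric line bundle $L=L(H,\psi)$ on $B$, such that
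\begin{itemize}
\item $\gamma^*L\cong L$ for all $\gamma\in\Gamma$;
\item $H_1(B,\Q)\cong V$ as representations of $\Gamma$ over $\Q$;
\item $H^i(B,L)\ne0$ if and only if $i=1$.
\end{itemize}
The action of $\Gamma$ has a unique lift to $L$ which is trivial on the fibre at $0$.
Hence $\Gamma$ acts on the vector space $W=H^1(B,L)$.

\begin{lemma}
\label{lem:pairs}
There are index one pairs $(B_1,L_1),\ldots,(B_s,L_s)$ which are permuted up to isomorphism by $\Aut(\C)$.
For each of them, the eigenvalues of elements of $\Gamma$ on $W$ are algebraic integers.
\end{lemma}

\begin{proof}
Choose a CM type $\Phi$ of $k$, containing the embedding used in section 3.
This makes $U=V\otimes_\Q\R$ into a complex vector space. With $\Lambda=\cO_k^{d+1}$, the quotient $B_1=U/\Lambda$ is a power of an abelian variety with complex multiplication.
For $\sigma\in\Phi$, let $h_\sigma$ be the completion at $\sigma$ of the Hermitian form $(-,-)$ on $V$.
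For $\delta\in k$ with $\bar\delta=-\delta$, put
\[
	H=\sum_{\sigma\in\Phi}2\im(\sigma\delta)\cdot h_\sigma,
	\qquad\text{so that}\qquad
	\im H(x,x')=-\Tr_{k/\Q}\big(\delta\cdot(x,x')\big)
\]
for $x,x'\in V$.
We choose $\delta$ so that the indefinite summand of $H$ is a positive multiple of $h$, the other summands are positive definite, and $\im H$ is even on $\Lambda$.
With $L_1=L(H,1)$ we have an index one pair.

The variety $B_1$, its endomorphisms and the symmetric bundle $L_1$ are defined over a number field $K$.
Let $(B_i,L_i)$ be the conjugates of $(B_1,L_1)$ under the embeddings of $K$ in $\C$.
Conjugation preserves the dimensions of the groups $H^\bullet(B,L)$.
It also preserves the Tate modules as representations of $\Gamma$, and two rational representations which become isomorphic over an extension field are isomorphic.
The conjugates are therefore index one pairs.

By \cite{serre-tate} we may choose $K$ so that $B_1$ extends to an abelian scheme $\mathcal B$ over $\cO_K$.
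Extend $L_1$ to a line bundle $L'$ on $\mathcal B$.
Each $\gamma$ extends to an automorphism of $\mathcal B$.
The isomorphism $\gamma^*L_1\to L_1$ is a rational section of $L'\otimes(\gamma^*L')^{-1}$, whose divisor is a sum of fibres.
It is the identity along the zero section, so this divisor is $0$.
Thus $\gamma$ acts on the finitely generated $\cO_K$-module $H^1(\mathcal B,L')$, whose image spans $W$.
This proves the last statement for $B_1$, and hence for its conjugates.
\end{proof}

\begin{lemma}
\label{lem:coordinates}
For any index one pair, there are complex coordinates $x_0,\ldots,x_{g-1}$ on $U$ with
\[
	H(x,x)=-|x_0|^2+|x_1|^2+\cdots+|x_{g-1}|^2,
\]
in which $\Gamma$ acts by block diagonal matrices.
The block on $x_0,\ldots,x_d$ is either $\gamma$ for all $\gamma\in \Gamma$, or $\bar\gamma$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
As a real representation, $U\cong V\otimes\R=\C^{d+1}\oplus U'$, where $U'$ has an invariant inner product.
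Since $\Gamma$ is Zariski dense in $\SU(d,1)$ and $d\ge2$, the real representation $\C^{d+1}$ is irreducible, with endomorphism ring $\C$.
It is unbounded, so it does not occur in $U'$ or in the dual of $U'$.
Hence the two summands are $H$-orthogonal complex subspaces of $U$.
On the first of them the complex structure is $\pm i$, and $H(x,x)$ is a real multiple of $h(x,x)$.
The form $H$ is non-degenerate with just one negative eigenvalue.
As $d\ge2$, this multiple must be positive, and $H$ must be positive definite on $U'$.
\end{proof}

We call the pair \emph{direct} in the first case and \emph{conjugate} in the second. The pair $(B_1,L_1)$ is direct.

\subsection{Harmonic representatives}

Let $(B,L)$ be one of the pairs in Lemma \ref{lem:pairs}.
We write the formulae of this subsection for a direct pair. For a conjugate pair they hold with $\gamma$ acting on $\cH$ through $\bar\gamma$.

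After multiplying by $e^{-\pi H(x,x)/2}$, the smooth sections of $L$ become the functions on $U$ with
\begin{equation}
	\label{eq:sections}
	f(x+\lambda)=\psi(\lambda)e^{\pi i\im H(x,\lambda)}f(x).
\end{equation}
We have $\gamma f=f\circ\gamma^{-1}$, and we put $\|f\|^2=\int_B|f|^2$, where $B$ has mass $1$.
For $\nu\in U$ there are covariant derivatives
\[
	\nabla_\nu=\sum_i\nu_i\frac{\partial}{\partial x_i}-\frac\pi2H(\nu,x),
	\qquad
	\bar\nabla_\nu=\sum_i\bar\nu_i\frac{\partial}{\partial\bar x_i}+\frac\pi2H(x,\nu),
\]
and the adjoint of $\bar\nabla_\nu$ is $-\nabla_\nu$.
Writing $\nabla_i$ and $\bar\nabla_i$ for the coordinate directions, we define
\[
	a_0=-\frac{\nabla_0}{\sqrt\pi},\quad
	a_0^*=\frac{\bar\nabla_0}{\sqrt\pi},
	\qquad\qquad
	a_i=\frac{\bar\nabla_i}{\sqrt\pi},\quad
	a_i^*=-\frac{\nabla_i}{\sqrt\pi}\quad(i\ge1).
\]
Then $[a_i,a_i^*]=1$ for each $i$, and all other pairs of these operators commute.
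The space $W$ is the first cohomology of the Dolbeault operator, which we normalize as
\[
	D=\pi^{-1/2}\,\bar\partial=a_0^*\,d\bar x_0+\sum_{i\ge1}a_i\,d\bar x_i .
\]
Since $H^0(B,L)=0$, the operator $D$ is injective on sections.

For $z\in\cH$ we put $z_i=0$ for $i>d$, and we regard $n_z$ as a vector in $U$. Let
\[
	z\cdot a^*=\sum_{i=1}^dz_ia_i^*,
	\qquad
	\xi_z=d\bar x_0-\sum_{i=1}^dz_i\,d\bar x_i .
\]
The constant form $\xi_z$ is $\nu\mapsto-H(n_z,\nu)$, so $\gamma\xi_z=j(\gamma,z)\xi_{\gamma z}$.
Changing the sign of $H$ on the line $\C n_z$ gives a flat K\"ahler metric $H_z$ on $B$.
Each $w\in W$ has a unique representative $\alpha_z(w)$ which is harmonic for $H_z$.
By uniqueness,
\begin{equation}
	\label{eq:alpha}
	\gamma\,\alpha_z(w)=\alpha_{\gamma z}(\gamma w).
\end{equation}

\begin{lemma}
\label{lem:harmonic}
The harmonic forms for $H_z$ are the forms $f\xi_z$, where
\begin{equation}
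	\label{eq:harmonic}
	(a_0+z\cdot a^*)f=0,
	\qquad
	(a_i+z_ia_0^*)f=0\quad(i\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $z=0$. By the commutation relations, $DD^*+D^*D$ acts on the coefficient of $d\bar x_I$ as $\sum_ia_i^*a_i+\epsilon_I$, where $\epsilon_I$ is the size of the symmetric difference of $I$ and $\{0\}$.
This proves the lemma for $z=0$.
In general, \eqref{eq:harmonic} says that $f$ is killed by $\nabla_{n_z}$, and by $\bar\nabla_\nu$ for all $\nu$ orthogonal to $n_z$.
This description does not involve coordinates, so the general case follows from the first by a change of $H$-orthonormal basis.
\end{proof}

We may therefore write $\alpha_z(w)=f_z(w)\,\xi_z$.

\begin{lemma}
\label{lem:series}
Fix $w\in W$ and write $f_z=f_z(w)$.
There is a unique section $F_z=F_z(w)$ of $L$ with
$DF_z=\alpha_z(w)-\alpha_0(w)$.
The functions $f_z(x)$ and $F_z(x)$ are smooth on $\cH\times U$ and holomorphic in $z$, and
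\begin{gather}
	\label{eq:norms}
	\|f_z\|^2=\frac{\|f_0\|^2}{1-|z|^2},
	\qquad
	\|F_z\|^2=-\log(1-|z|^2)\cdot\|f_0\|^2,\\
	\label{eq:relations}
	a_0^*F_z=f_z-f_0,
	\qquad
	a_iF_z=-z_if_z,
	\qquad
	\frac{\partial F_z}{\partial z_i}=-a_i^*f_z
	\qquad(1\le i\le d).
\end{gather}
Each iterated covariant derivative of $f_z$ is bounded on $B$ by a constant times a power of $(1-|z|)^{-1}$.
\end{lemma}

\begin{proof}
The section $f_0$ is killed by every $a_i$. Consider the series
\[
	f=\sum_{m\ge0}\frac{(-1)^m}{m!}(a_0^*)^m(z\cdot a^*)^mf_0,
	\qquad
	F=\sum_{m\ge1}\frac{(-1)^m}{m!}(a_0^*)^{m-1}(z\cdot a^*)^mf_0 .
\]
In each series the terms are orthogonal. The $m$-th terms have squared norms $|z|^{2m}\|f_0\|^2$ and $\frac1m|z|^{2m}\|f_0\|^2$ respectively.
They are eigenvectors of $\sum a_i^*a_i$ with eigenvalue at most $2m$, so a fixed monomial in the $a_i$ and $a_i^*$ multiplies their norms by at most a polynomial in $m$.
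By the Sobolev inequality, both series converge with all derivatives, locally uniformly in $z$, and have the stated growth.

Applying the commutation relations term by term, we find that $f$ satisfies \eqref{eq:harmonic}, that $f$ and $F$ satisfy \eqref{eq:relations}, and that $a_iF=0$ for $i>d$.
Hence $DF=f\xi_z-f_0\xi_0$.
Thus $f\xi_z$ is harmonic and represents $w$, so $f=f_z$ and $F=F_z$.
Summing the squared norms gives \eqref{eq:norms}.
\end{proof}

\begin{lemma}
\label{lem:finite}
The group $\Gamma$ acts on $W$ through a finite quotient.
\end{lemma}

\begin{proof}
By \eqref{eq:norms}, the quantity $\|w\|^2=(1-|z|^2)\|f_z(w)\|^2$ does not depend on $z$.
By \eqref{eq:alpha} we have $f_{\gamma z}(\gamma w)=j(\gamma,z)\,\gamma f_z(w)$, so \eqref{eq:j} shows that $\|\gamma w\|=\|w\|$.
This applies to all the pairs in Lemma \ref{lem:pairs}.
The eigenvalues of $\gamma$ are therefore algebraic integers whose conjugates all have absolute value $1$, and so are roots of unity.
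Since $\gamma$ is unitary, it has finite order on $W$.
By Schur's theorem, a finitely generated linear torsion group is finite.
\end{proof}

From now on we shrink $\Gamma$ so that it acts trivially on $W$ for each of our pairs. Then \eqref{eq:alpha} and the injectivity of $D$ give
\begin{equation}
	\label{eq:cocycle}
	f_{\gamma z}=j(\gamma,z)\,\gamma f_z,
	\qquad
	F_{\gamma z}=\gamma F_z+F_{\gamma0}.
\end{equation}

\subsection{The differentials and their periods}

For $u\in U$ and $w\in W$, let $\theta_{u,w}$ be the differential of the holomorphic function
\[
	z\mapsto
	\begin{cases}
		F_z(w)(u)&\text{for a direct pair,}\\[1mm]
		\overline{F_{\bar z}(w)(u)}&\text{for a conjugate pair.}
	\end{cases}
\]
In both cases \eqref{eq:cocycle} gives $\gamma^*\theta_{\gamma u,w}=\theta_{u,w}$.
By \eqref{eq:sections}, translating $u$ by an element of $\Lambda$ multiplies $\theta_{u,w}$ by a constant of absolute value $1$.
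Hence the closed $2$-form
\[
	\eta_u=\frac{i}{2\pi\dim W}\sum_w\theta_{u,w}\wedge\bar\theta_{u,w}
\]
depends only on the image of $u$ in $B$. Here $w$ runs over an orthonormal basis of $W$.

\begin{proposition}
\label{prop:average}
The forms $\eta_u$ depend smoothly on $u\in B$, and
\[
	\gamma^*\eta_{\gamma u}=\eta_u,
	\qquad
	\int_B\eta_u\,du=\omega .
\]
\end{proposition}

\begin{proof}
Only the last formula needs proof.
For a holomorphic function $G$ we have $dG\wedge d\bar G=\partial\bar\partial|G|^2$.
If $\|w\|=1$ then \eqref{eq:norms} gives
$\int_B\theta_{u,w}\wedge\bar\theta_{u,w}\,du=-\partial\bar\partial\log(1-|z|^2)$.
\end{proof}

Let $\Theta_N$ be the space spanned by the forms $\theta_{u,w}$ with $u\in\frac1N\Lambda$, taken over all the pairs $(B_i,L_i)$. It is finite dimensional and $\Gamma$-stable.
Let $\Gamma(N)$ be the subgroup of $\Gamma$ acting trivially on every $B_i[2N^2]$.
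If $\gamma\in\Gamma(N)$ and $u\in\frac1N\Lambda$ then $\gamma^{-1}u-u\in2N\Lambda$.
As $\psi$ takes values in $\{\pm1\}$, it follows from \eqref{eq:sections} that $(\gamma f)(u)=f(u)$ for every section $f$.
Therefore the elements of $\Theta_N$ are $\Gamma(N)$-invariant.
By \eqref{eq:cocycle}, the period homomorphism of $\theta_{u,w}$ on $\Gamma(N)$ is
\[
	p_{u,w}(\gamma)=F_{\gamma0}(w)(u)
\]
for a direct pair, and is the complex conjugate of $p_{u,w}$ for a conjugate pair (with $\gamma 0$ interpreted as in section 4.2).

\begin{lemma}
\label{lem:rational}
The period homomorphisms of the elements of $\Theta_N$, together with their complex conjugates, span a subspace of $\Hom(\Gamma(N),\C)$ which is defined over $\Q$.
\end{lemma}

\begin{proof}
Let $P$ be the span of the homomorphisms $p_{u,w}$.
It is enough to show that $P$ is stable under $\Aut(\C)$. For then $P$ is defined over $\Q$; in particular it is stable under complex conjugation, and so it is the space in the statement.

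Let $\mathfrak m_u$ be the ideal sheaf of a point $u\in B[N]$, and let $L_u$ be the fibre of $L$ there.
We have an exact sequence of representations of $\Gamma(N)$,
\[
	0\to L_u\to H^1(B,\mathfrak m_uL)\to W\to0,
\]
in which the action on the outer terms is trivial.
For any lift $\tilde w$ of $w$, the map $\gamma\mapsto\gamma\tilde w-\tilde w$ is a homomorphism $\Gamma(N)\to L_u$.

The sheaf $\mathfrak m_uL$ has a fine resolution, obtained from the Dolbeault complex by requiring the sections in degree zero to vanish at $u$.
Hence $H^1(B,\mathfrak m_uL)$ is the space of closed $(0,1)$-forms, modulo the forms $Df$ with $f(u)=0$.
Up to a non-zero constant, the subspace $L_u$ is embedded by $f(u)\mapsto[Df]$.
Taking $\tilde w=[\alpha_0(w)]$, we get
\[
	\gamma\tilde w-\tilde w=[\alpha_{\gamma0}(w)-\alpha_0(w)]=[DF_{\gamma0}(w)].
\]
Thus $P$ is spanned by the homomorphisms $\gamma\mapsto\gamma\tilde w-\tilde w$, composed with linear forms on $L_u$.
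By GAGA this description is purely algebraic.
As $\Aut(\C)$ permutes the pairs $(B_i,L_i)$ and their $N$-torsion points, it preserves $P$.
\end{proof}

The last lemma of this section is needed only to make our modular forms vanish at the cusps.

\begin{lemma}
\label{lem:cusp}
Suppose that $\Gamma$ has cusps and that $N$ is sufficiently divisible.
Then for every cusp $v$, some element of $\Theta_N$ has a non-zero period on $\Gamma(N)\cap\Gamma_v$.
\end{lemma}

\begin{proof}
As $\Theta_N$ is $\Gamma$-stable and there are finitely many orbits of cusps, we may treat one cusp at a time.
We use the pair $(B_1,L_1)$, for which $U=\C^{d+1}$ and $\psi=1$, and we take $b=(1,1,0,\ldots,0)$ as in section 3.

Let $u\in b^\perp$.
By \eqref{eq:sections}, the restriction of a section $f$ to the line $u+\C b$ is periodic under the lattice $\Lambda\cap\C b$.
Let $I_u(f)$ be its mean value. This is a non-zero continuous linear form on the smooth sections.
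Along the line, $\nabla_b$ and $\bar\nabla_b$ are ordinary derivatives, so
\begin{equation}
	\label{eq:mean}
	I_u\circ(a_0^*+a_1)=0,
	\qquad
	I_u\circ(a_0+a_1^*)=0 .
\end{equation}
For $i\ge2$, the operators $a_i$ and $a_i^*$ act on functions on $b^\perp$, and they commute with taking mean values.

We first show that the function $\phi(u)=I_u(f_0(w))$ on $b^\perp$ is non-zero for some $w$.
Suppose not. Then $I_0$ kills every monomial in $a_2^*,\ldots,a_d^*$ applied to any $f_0(w)$.
By \eqref{eq:mean} and induction on the degree, the same is true for monomials in $a_0^*,\ldots,a_d^*$.
These vectors span the eigenspaces of the elliptic operator $\sum a_i^*a_i$: an eigenvector $f$ with eigenvalue $\mu>0$ is equal to $\mu^{-1}\sum a_i^*(a_if)$, and $a_if$ has eigenvalue $\mu-1$.
Their span is therefore dense in the smooth sections, which contradicts $I_0\ne0$.

Fix such a $w$. Since $a_2\phi=0$ we have $\phi=a_2a_2^*\phi$, so $a_2^*\phi\ne0$.
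We may therefore choose $u$ in the dense subset $V\cap b^\perp$ with $I_u(a_2^*f_0)\ne0$.
Apply the first equation of \eqref{eq:mean} to $a_2^*F_z$. By \eqref{eq:relations}, this gives
$(1-z_1)I_u(a_2^*f_z)=I_u(a_2^*f_0)$.
Hence the holomorphic function $G(z)=I_u(F_z)$ satisfies
\[
	\frac{\partial G}{\partial\zeta_2}
	=(1-z_1)\frac{\partial G}{\partial z_2}
	=-I_u(a_2^*f_0),
\]
where $z_1$ is held fixed. This is a non-zero constant.
By Lemma \ref{lem:koecher}, $G$ is not invariant under any subgroup of finite index in $\Gamma_v$.

Elements of $\Gamma_v$ fix $b$ and move $u$ by a multiple of $b$.
Those which move $u$ by an element of $\Lambda$ form a subgroup $\Delta$ of finite index.
For $\gamma\in\Delta$ and $u'\in u+\C b$, equation \eqref{eq:cocycle} gives
$F_{\gamma z}(u')-F_z(u')=F_{\gamma0}(u')$.
As $G$ is not $\Delta$-invariant, the right hand side is non-zero for some $\gamma$ and some $u'$, and by continuity we may take $u'\in V$.
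Then $\theta_{u',w}$ has a non-zero period on every positive power of $\gamma$, and it lies in $\Theta_N$ as soon as $Nu'\in\Lambda$.
\end{proof}

\section{Proof of Theorem \ref{thm:ample}}

Choose smooth cycles forming a basis of $H_2(\Gamma\backslash\cH,\R)$, and lift them to finite chains $\Sigma_1,\ldots,\Sigma_r$ in $\cH$.
For each of our pairs, we apply Lemma \ref{lem:average} to the action of $\Gamma$ on the torus $B_i$ and the smooth function
\[
	\phi(u)=\left(\int_{\Sigma_1}\eta_u,\ldots,\int_{\Sigma_r}\eta_u\right).
\]
Fix an $N$ which is divisible enough for all these applications and for Lemma \ref{lem:cusp}.
We obtain positive $\Gamma$-invariant weights $c_i$ on $B_i[N]$. Consider the form
\begin{equation}
	\label{eq:eta}
	\eta=\frac1s\sum_{i=1}^s\ \sum_{u\in B_i[N]}c_i(u)\,\eta_u .
\end{equation}
By Proposition \ref{prop:average}, $\eta$ is a closed $\Gamma$-invariant form with the same integral as $\omega$ over each of our cycles.
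It is therefore cohomologous to $\omega$ on $\Gamma\backslash\cH$.

Put $\Gamma_1=\Gamma(N)$ and $X=\Gamma_1\backslash\cH$.
By Lemma \ref{lem:koecher}, the elements of $\Theta_N$ are holomorphic $1$-forms on $\tilde X$.
The map $\Gamma_1\to H_1(\tilde X,\Z)$ is surjective, so Lemma \ref{lem:rational} shows that $\Theta_N\oplus\bar\Theta_N$ is a rational Hodge substructure of $H^1(\tilde X,\C)$.
Hence the image of the period map
\[
	p:\Gamma_1\to\Theta_N^*
\]
is a lattice $\Lambda_A$, and $A=\Theta_N^*/\Lambda_A$ is a quotient of the Albanese variety of $\tilde X$.
Let $a:\tilde X\to A$ be the resulting morphism.

The elements of $\Theta_N$ are the invariant holomorphic $1$-forms on $A$.
Thus \eqref{eq:eta} expresses $\eta$ as $a^*\beta$ for an invariant $(1,1)$-form $\beta$ on $A$.
Since the weights are positive and the forms $\theta_{u,w}$ which appear span $\Theta_N$, the form $\beta$ is positive definite.
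The kernel of $H^2(\tilde X,\R)\to H^2(X,\R)$ is spanned by the classes $[T_v]$.
Therefore the equation
\begin{equation}
	\label{eq:class}
	c_1(\cL)=a^*\xi+\sum_vr_v[T_v]
\end{equation}
has a solution with $\xi=[\beta]$ and $r_v\in\R$.

\begin{lemma}
Equation \eqref{eq:class} has a solution in which $\xi\in\NS(A)_\Q$ is ample and the $r_v$ are positive rational numbers.
\end{lemma}

\begin{proof}
By semi-simplicity of polarizable Hodge structures, $H^2(A,\Q)=\NS(A)_\Q\oplus\mathcal T$, where the Hodge structure $\mathcal T$ has no subquotient isomorphic to $\Q(-1)$.
Write $[\beta]=\xi+\tau$ with $\xi\in\NS(A)_\R$ and $\tau\in\mathcal T_\R$.
The subspaces $a^*\mathcal T$ and $\NS(\tilde X)_\Q$ have zero intersection, and this remains true over $\R$.
Since $a^*[\beta]$ and $a^*\xi$ both lie in $\NS(\tilde X)_\R$, we have $a^*\tau=0$.
Hence $\xi$ also solves \eqref{eq:class}.

Choose an ample class $\xi_0$ on $A$, and $\epsilon>0$ such that $[\beta]-\epsilon\xi_0$ is still a K\"ahler class.
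Integration over a curve in $A$ is a morphism of Hodge structures to $\Q(-1)$, so it vanishes on $\mathcal T$.
It follows that $\xi-\epsilon\xi_0$ is nef, and so $\xi$ lies in the ample cone.
This cone is open, and \eqref{eq:class} is a system of linear equations in $\xi$ and the $r_v$ with rational coefficients.
We may therefore take $\xi$ and the $r_v$ to be rational.

By Lemma \ref{lem:cusp}, the map $a$ is not constant on $T_v$.
Choose a curve $C\subset T_v$ which it does not contract.
As $\cL$ is trivial on $T_v$, equation \eqref{eq:class} gives
$-r_v\,(T_v\cdot C)=a^*\xi\cdot C>0$.
The conormal bundle of $T_v$ is ample, so $T_v\cdot C<0$, and hence $r_v>0$.
\end{proof}

Theorem \ref{thm:ample} follows on multiplying \eqref{eq:class} by an integer $n$ which clears denominators and kills torsion.
\qed

\section{Proof of Theorem \ref{thm:main}}

We keep the notation of section 5, and identify $\Lambda_A$ with $\Z^e$.
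Let $H_A$ be the positive definite Hermitian form on $\Theta_N^*$ attached to $M$.
Lift $a$ to a holomorphic map $\mathbf a:\cH\to\Theta_N^*$, so that $\mathbf a(\gamma z)=\mathbf a(z)+p(\gamma)$.

\begin{lemma}
\label{lem:unit}
There is a nowhere vanishing holomorphic function $\Psi$ on $\cH$, such that
\[
	\rho(z)=|\Psi(z)|^2\,(1-|z|^2)^n\,e^{\pi H_A(\mathbf a(z),\mathbf a(z))}
\]
is $\Gamma_1$-invariant and decays exponentially at every cusp.
\end{lemma}

\begin{proof}
The line bundle $\cL^n(-\sum m_vT_v)\otimes a^*M^{-1}$ on the projective manifold $\tilde X$ has zero Chern class. It therefore has a flat unitary connection compatible with its holomorphic structure.
Choose a non-zero parallel section of its pull-back to $\cH$.
This section is holomorphic and nowhere zero, and $\Gamma_1$ acts on it by a unitary character.
Let $\Psi$ be its coefficient in the frame given by $n_z$ and the standard trivialization of $M$ over $\Theta_N^*$.
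Then $\rho$ is its squared norm for the metrics on $\cL$ and $M$ described in section 3, so $\rho$ is invariant.
Near any point of $T_v$ we have $\rho=O(y^n|q|^{2m_v})$, and $m_v>0$.
\end{proof}

Given a rational number $\kappa>0$, put $t=\kappa/n$.
Since $\cH$ is simply connected, we may fix a holomorphic branch of $\Psi^t$.
Choose $R_0$ so that $t\im H_A$ takes values in $4\Z$ on the lattice $R_0\Lambda_A$.
For $\gamma\in\Gamma_{R_0}$ define
\[
	\ell(\gamma,z)=\frac{\Psi^t(\gamma z)}{\Psi^t(z)}\,
	\exp\left(\pi tH_A(\mathbf a(z),p(\gamma))+\frac{\pi t}2H_A(p(\gamma),p(\gamma))\right).
\]
The first factor is a coboundary. The second is pulled back from the automorphy factor of $L(tH_A,1)$ on the abelian variety $A_0=\Theta_N^*/R_0\Lambda_A$.
Hence $\ell$ satisfies the cocycle relation.
By the invariance of $\rho$ and by \eqref{eq:j},
\[
	|\ell(\gamma,z)|^2=\left(\frac{1-|z|^2}{1-|\gamma z|^2}\right)^{nt}=|j(\gamma,z)|^{2\kappa}.
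\]
Thus $\ell$ is a multiplier system of weight $\kappa$.

Let $\psi$ be a unitary character of $R_0\Lambda_A$.
For a holomorphic section $\vartheta$ of $L(tH_A,\psi)$ on $A_0$, put
\begin{equation}
	\label{eq:form}
	f(z)=\Psi^t(z)\,\vartheta(\mathbf a(z)).
\end{equation}
Then $f(\gamma z)=\psi(p(\gamma))\,\ell(\gamma,z)f(z)$ for $\gamma\in\Gamma_{R_0}$. Moreover
\[
	|f(z)|^2(1-|z|^2)^\kappa
	=\rho(z)^t\cdot|\vartheta(\mathbf a(z))|^2e^{-\pi tH_A(\mathbf a(z),\mathbf a(z))}.
\]
The second factor on the right comes from a continuous function on $A_0$, so it is bounded.
By Lemma \ref{lem:unit}, $f$ is a cusp form.

We now use the fact that $H_A$ is positive definite.
The bundle $L(tH_A,\psi)$ is the square of the ample bundle $L(\frac t2H_A,\psi')$, where $\psi'$ is any character with square $\psi$. It therefore has no base points.
Since $\Psi$ does not vanish, the forms \eqref{eq:form} attached to any one $\psi$ have no common zero.
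The case $\psi=1$ is the first part of the theorem.

If $R$ is a multiple of $R_0$, then there are $[\Gamma_{R_0}:\Gamma_R]$ characters $\psi$ which are trivial on $R\Lambda_A$.
Each gives a non-zero element of $S(\Gamma_R,\ell)$.
These elements transform under $\Gamma_{R_0}$ by distinct characters, so they are linearly independent.
This proves the second part.
\qed

\bigskip

To recover residual finiteness, take $\kappa=\frac1m$, so that $\ell^m=\chi\cdot j$.
On a subgroup $\Gamma'$ of finite index, the image of $\chi$ is free abelian, so $\chi$ is the $m$-th power of a character.
Dividing $\ell$ by that character gives a cocycle whose $m$-th power is $j$, which is the same thing as a lift of $\Gamma'$ to the connected $m$-fold cover of $\SU(d,1)$.
The pre-image of $\Gamma$ in this cover contains a copy of $\Gamma'$ with finite index, and so is residually finite.
The pre-image in the universal cover embeds in the product of these groups over all $m$.

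\section{Vector-valued forms}

Let $\cE$ be the homogeneous vector bundle on $\cH$ whose fibre at $z$ is the dual of $\C^{d+1}/\C n_z$; the cotangent bundle is $\cE\otimes\cL$.
Let $\mu=(\mu_1\ge\cdots\ge\mu_r>0)$ be a partition with $0\le r\le d-1$ parts, and let $\cE_\mu$ be the result of applying the corresponding Schur functor to $\cE$.
A \emph{modular form of type $(\mu,\kappa)$} is a holomorphic section $f$ of $\cE_\mu$ satisfying
\[
	f(\gamma z)=\ell(\gamma,z)\cdot\gamma\big(f(z)\big)
\]
for a multiplier system $\ell$ of weight $\kappa$.
Cusp forms are defined as before, using the invariant metric on $\cE_\mu$.
Every irreducible representation of the stabilizer of a point in the universal cover of $\SU(d,1)$ which is unitary corresponds to one such type, with $\kappa$ real.

\begin{theorem}
\label{thm:vector}
Let $\Gamma\subset\SU(d,1)$ be arithmetic of the first kind, let $\mu$ have $r\le d-1$ parts, and let $\kappa$ be rational.
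If $\kappa>r$ then some subgroup of finite index in $\Gamma$ has a non-zero cusp form of type $(\mu,\kappa)$.
If $\kappa<r$ then none does.
\end{theorem}

\begin{proof}
A non-zero cusp form is square integrable, so it generates a unitary lowest weight representation of the universal cover of $\SU(d,1)$.
These representations are classified in \cite{ehw} and \cite{jakobsen}. In our notation, the one of type $(\mu,\kappa)$ is unitary if and only if $\kappa\ge r$.
This proves the second statement.

For the first, we use the pair $(B_1,L_1)$ and fix a non-zero $w\in W$.
For $u\in V$ and $m\ge1$, consider the homogeneous polynomial
\[
	g_{u,m}(z):\nu\mapsto(\nabla_\nu^mf_z)(u),
	\qquad\nu\in\C^{d+1}.
\]
The operators $\nabla_\nu$ commute with each other and $\nabla_{n_z}f_z=0$, so this polynomial depends only on $\nu$ modulo $n_z$.
Thus $g_{u,m}$ is a holomorphic section of $\Sym^m\cE$.
By \eqref{eq:cocycle}, it is a modular form with multiplier system $j$ on $\Gamma(N)$, for any $N$ with $Nu\in\Lambda$.
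In a fundamental region near a cusp, $(1-|z|)^{-1}$ is $O(y)$. Hence $g_{u,m}$ has at most polynomial growth at the cusps, by Lemma \ref{lem:series}.

At $z=0$, the coefficients of $g_{u,m}$ are non-zero multiples of the values at $u$ of the sections
\[
	(a_1^*)^{i_1}\cdots(a_d^*)^{i_d}f_0,
	\qquad i_1+\cdots+i_d=m .
\]
These sections are orthogonal and non-zero, and $V$ is dense in $U$.
The values $g_{u,m}(0)$ therefore span the fibre of $\Sym^m\cE$ at $0$.

By Pieri's rule there is an equivariant surjection $\Sym^{\mu_1}\cE\otimes\cdots\otimes\Sym^{\mu_r}\cE\to\cE_\mu$.
We can choose $u_1,\ldots,u_r$ so that the image $g$ of $g_{u_1,\mu_1}\otimes\cdots\otimes g_{u_r,\mu_r}$ is non-zero at $0$.
Then $g$ is a modular form of type $(\mu,r)$ with polynomial growth, on a subgroup of finite index.
By Theorem \ref{thm:main} there is a non-zero scalar cusp form $f$ of weight $\kappa-r$ on another such subgroup.
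On the intersection of the two, $f\cdot g$ is a non-zero cusp form of type $(\mu,\kappa)$.
\end{proof}

\end{document}
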